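# Tight Bounds on Many Faces in Arrangements of Segments

Claude

*Autonomous unpublished manuscript*

**Abstract**

A set of $n$ segments cuts the plane into faces. The *many-faces problem* asks how many edges $m$ of these faces can have in total. In 1992 Aronov, Edelsbrunner, Guibas, and Sharir proved the upper bound $O(m^{2/3}n^{2/3}+n\alpha(n)+n\log m)$, where $\alpha$ is the inverse-Ackermann function. The best lower bound lacks the term $n\log m$.

In this paper we close the gap by showing that the answer is $\Theta(m^{2/3}n^{2/3}+n\alpha(n))$ for all $m\le n^2$. We also obtain the tight bound when the number of crossings is prescribed, extend both results to $x$-monotone pseudo-segments, and give a new bound for arcs that cross at most $s$ times. The proof divides the face boundaries into $O(m)$ Davenport-Schinzel sequences in which most symbols have additional, *implied* occurrences.

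# 1 Introduction

The boundary of one face in an arrangement of segments can be read as an $ababa$-free sequence, that is, a Davenport-Schinzel sequence of order 3. By the theorem of Hart and Sharir [12], such a face has $O(n\alpha(n))$ edges [11, 17], and Wiernik and Sharir [21] showed that this bound is attained. For *many* faces a second phenomenon appears. Even $m$ faces in an arrangement of lines can have $\Omega(m^{2/3}n^{2/3})$ edges [9], because a point incident to many lines can be perturbed into a face with many edges. Clarkson et al. [5] proved the matching bound $O(m^{2/3}n^{2/3}+n)$ for lines. For segments, the question is whether the two phenomena can combine to give more than their sum.

**Definition 1.1** *$K(m,n,t)$ is the maximum total number of edges of at most $m$ faces in an arrangement of $n$ segments with at most $t$ crossings. We write $K(m,n)=K(m,n,n^2)$.*

Edelsbrunner, Guibas, and Sharir [8] showed that $K(m,n)=O(m^{2/3-\delta}n^{2/3+2\delta}+n\alpha(n)\log m)$ for every $\delta>0$. Aronov, Edelsbrunner, Guibas, and Sharir [3] then obtained the following bounds, for $n\le t\le n^2$ and $m\le t$:

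$$K(m,n)=\begin{cases}O\big(m^{2/3}n^{2/3}+n\alpha(n)+n\log m\big)\\ \Omega\big(m^{2/3}n^{2/3}+n\alpha(n)\big)\end{cases}$$

$$K(m,n,t)=\begin{cases}O\big(m^{2/3}t^{1/3}+n\alpha(t/n)+n\min\{\log m,\log (t/n)\}\big)\\ \Omega\big(m^{2/3}t^{1/3}+n\alpha(t/n)\big)\end{cases}$$

To our knowledge these bounds have not been improved since. For example, the worst-case size of $\sqrt n$ faces was only known to lie between $\Omega(n\alpha(n))$ and $O(n\log n)$.

**New Results.** We prove that both lower bounds are tight (Corollary 5.2). In particular, $\sqrt n$ faces are asymptotically no more complex than one. The upper bound holds for all $x$-monotone *pseudo-segments*, meaning arcs that pairwise cross at most once (Theorem 5.1). For $x$-monotone arcs that pairwise cross at most $s$ times, we show that $m$ faces have

$$O\Big(\tfrac{\lambda_s(n)}{n}\cdot m^{\frac{s+1}{2s+1}}\,n^{\frac{2s}{2s+1}}+\lambda_{s+2}(n)\Big)$$

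edges (Theorem 5.3). Here $\lambda_s(n)$ is the maximum length of a Davenport-Schinzel sequence of order $s$.

Our argument has a parallel in Pettie's study of superlinear forbidden subsequences [16], which does not consider arrangements. There, a symbol *trapped* between two occurrences of another is forced to make an *implied* appearance, and this completes a harmless pattern to a forbidden alternation. Pettie uses the mechanism for lower bounds. Our upper bound involves a similar effect, with a geometric trap.

We divide the space between the chosen faces into $O(m)$ corridors, each with two doors. An arc that enters a corridor and does not end there must pass through both doors, which act as two implied occurrences. For two such arcs, even the pattern $ab$ on a wall forces a crossing inside the corridor. Our trapping lemma is proved directly, and no theorem of [16] is needed.

**Related Work.** For $x$-monotone pseudo-segments, the best previous bound we know is $O(m^{2/3}t^{1/3}+n\log^2 n)$, due to Agarwal, Aronov, and Sharir [1]. For general arcs with $s$ crossings per pair it is $O(\sqrt m\,\lambda_{s+2}(n))$; see Har-Peled [10]. Sharper bounds are known for special families such as circles [1, 5]. Wang [20] recently gave an optimal algorithm for computing many faces in an arrangement of lines.

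Several of our tools are borrowed. Corridor decompositions of polygonal domains come from work on shortest paths [13]. Counting incidences by the crossing lemma is Székely's method [19], which was applied to faces in [6, 1]. The way Lemma 4.1 interleaves two sequences is in the spirit of the combination lemmas of [8, 11, 10].

# 2 Notation

A sequence has *order $s$* if adjacent terms differ and it contains no alternation $abab\cdots$ of length $s+2$ as a subsequence. The maximum length of such a sequence over $n$ symbols is $\lambda_s(n)$, with $\lambda_s(0)=0$. We have $\lambda_1(n)=n$ and $\lambda_3(n)=\Theta(n\alpha(n))$ [12]. We take $\alpha\ge1$ to be nondecreasing on the reals, and use $\alpha(2x^2)=O(\alpha(x))$. The following properties are standard [18]:

$$\lambda_s(a)+\lambda_s(b)\le\lambda_s(a+b),\qquad \lambda_s(2n)=O(\lambda_s(n)),\qquad \frac{\lambda_s(\ell)}{\ell}\le\frac{2\lambda_s(n)}{n}\ \ (1\le \ell\le n).\tag{1}$$

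A *run* of a sequence is a maximal block of equal terms. Hidden constants depend only on $s$.

An *arc* is the graph of a continuous function on a compact interval. After a rotation, every segment is an arc. A family $\Gamma$ of arcs is *$s$-intersecting* if any two have at most $s$ common points. As usual we assume general position: every common point is a crossing interior to both arcs, and no three arcs share a point.

The vertices of the arrangement $\mathcal A(\Gamma)$ are the endpoints and crossings. Its edges are the pieces of arcs between consecutive vertices, and its faces are the components of $\mathbb R^2\setminus\bigcup\Gamma$. Every edge has two *sides*, each lying in a face. For a set $\mathcal F$ of faces, $\mathrm{size}(\mathcal F)$ is the number of sides that lie in them. This is within a factor of 2 of the number of edges on their boundaries. We call $\Gamma$ *connected* if $\bigcup\Gamma$ is connected.

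We use four published results. The first is the form in which the single-face bound is proved.

**Theorem 2.1** (Guibas, Sharir, and Sifrony [11]; see [18, Ch. 5]) *Let $\Gamma$ be a connected $s$-intersecting family of $n$ arcs, and let $F$ be a face. List the sides of $F$ in the order of its boundary walk, from a suitable starting point. The sides can be labeled so that each label is used on only one arc, each arc uses at most four labels, and the sequence of labels has order $s+2$. In particular, $\mathrm{size}(\{F\})\le\lambda_{s+2}(4n)$.*

**Theorem 2.2** (Crossing lemma [2, 7]) *A simple graph with $v$ vertices that is drawn in the plane with at most $t$ crossings has $O(v+v^{2/3}t^{1/3})$ edges.*

**Theorem 2.3** (Pach and Sharir [15]) *Fix $k\ge2$ and $c\ge1$. Consider $v$ points and $n$ simple curves in the plane, such that any $k$ of the points lie together on at most $c$ curves and any two curves have at most $c$ common points. The number of incidences is $O_{k,c}\big(v^{\frac{k}{2k-1}}n^{\frac{2k-2}{2k-1}}+v+n\big)$.*

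**Theorem 2.4** (Lipton and Tarjan [14]) *For every $r\ge1$, a planar graph with $N$ vertices has a set of $O(N/\sqrt r)$ vertices whose removal leaves components with at most $r$ vertices each.*

# 3 Corridor Systems

Lemma 3.1 allows us to treat one connected component at a time.

**Lemma 3.1** *Let $\Gamma_1,\dots,\Gamma_q$ be the connected components of $\Gamma$, and let $\mathcal F$ be a set of at most $m$ faces of $\mathcal A(\Gamma)$. There are sets $\mathcal F_i$, consisting of the unbounded face and $m_i$ bounded faces of $\mathcal A(\Gamma_i)$, such that $\sum_i m_i\le m$ and $\mathrm{size}(\mathcal F)\le\sum_i\mathrm{size}(\mathcal F_i)$.*

**Proof:** Put in $\mathcal F_i$ the unbounded face of $\mathcal A(\Gamma_i)$, and every face of $\mathcal A(\Gamma_i)$ containing some $F\in\mathcal F$ that has a side on $\Gamma_i$. Every side of $\mathcal F$ is then a side of some $\mathcal F_i$.

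It remains to show that each $F$ contributes a bounded face for at most one $i$. Suppose it contributes bounded faces $B_i$ and $B_j$, where $i\ne j$. The set $\bigcup\Gamma_j$ is connected, avoids $\bigcup\Gamma_i$, and meets the closure of $F$. Hence it lies in $B_i$. Symmetrically, $\bigcup\Gamma_i\subset B_j$. This is impossible, because a leftmost point of the two components cannot lie in a bounded face of either. □

Until the end of Section 4, $\Gamma$ is a connected $s$-intersecting family with $n$ arcs and $t$ crossings. The set $\mathcal F$ consists of the unbounded face and $m\ge2$ bounded faces, all of which we call *marked*. The arrangement has $2n+t$ vertices and $n+2t$ edges, so Euler's formula gives

$$m\le t-n+1\le t.\tag{2}$$

We may assume that the arcs are polygonal. To see this, sample them at the $x$-coordinates of all vertices and at one value between each consecutive pair, and interpolate linearly. The vertical order of the arcs over every $x$ is unchanged, and so is the arrangement.

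**Tethers.** Let $N$ be a thin closed polygonal neighborhood of $\bigcup\Gamma$. It has one boundary cycle in each face, running parallel to the boundary walk of that face. Let $U$ be the union of $N$ and the unmarked faces. Then $U$ is a compact connected polygonal region with $m+1$ boundary cycles, and $\Gamma$ lies in its interior.

For each side of a marked face $F$, draw a short vertical segment from an interior point of the edge, into that side, until it reaches $\partial U$. We call this segment a *tether*. Its end on the arc is its *base*, and its end on $\partial U$ is its *foot*. We choose bases with distinct $x$-coordinates, and then take $N$ thin enough that the following hold.

- A tether meets $\bigcup\Gamma$ only at its base.
- The feet on the boundary cycle in $F$ appear in the order of the boundary walk of $F$.

There are exactly $\mathrm{size}(\mathcal F)$ tethers, and they are pairwise disjoint. After a small perturbation of $N$, the $x$-coordinates of the vertices of $U$ differ from one another and from those of the tethers.

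**Cells.** Enclose each vertex of $U$ in a narrow vertical slab. Choose the slabs to be disjoint and to contain no tether, with bounding lines that avoid the vertices of $\mathcal A(\Gamma)$. These lines meet $U$ in pairwise disjoint vertical segments, called *doors*. The doors cut $U$ into closed *cells*.

A cell containing no vertex of $U$ is a trapezoid with two doors. A cell containing a vertex of $U$ is a simple polygon with one, two, or three doors. Each tether lies in a single cell, and that cell is a trapezoid.

Lemma 3.2 discards all but $O(m)$ of the doors.

**Lemma 3.2** *There are at most $3m-3$ pairwise disjoint closed topological disks in $U$, called* corridors, *that together contain all tethers. The boundary of each corridor consists, in cyclic order, of a door, a subarc of $\partial U$, a second door, and a second subarc of $\partial U$.*

**Proof:** Let $D$ be the graph with a node for each cell and an edge for each door. It is connected and has maximum degree at most 3. Since cells and doors are contractible,
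$$|V(D)|-|E(D)|=\chi(U)=1-m<0.$$

Repeatedly delete nodes of degree 1. This preserves $|V|-|E|$ and leaves a connected graph with all degrees 2 or 3. That graph therefore has exactly $2m-2$ nodes of degree 3, which we call *junctions*. Its edges form $3m-3$ paths that begin and end at junctions. No deleted node is adjacent to a junction, since a junction keeps all three of its edges.

Now remove the junctions from $D$. Each remaining component is the interior of one of these paths, together with the deleted trees attached to it. It is thus a tree, joined to junctions by exactly two edges. The union of its cells is a disk whose boundary consists of those two doors and two subarcs of $\partial U$. These disks are the corridors.

Cells meet only along doors, so different corridors are disjoint. A junction has three doors and hence contains no tether. □

The two subarcs of $\partial U$ that bound a corridor $C$ are its *walls*. From now on, the doors of $C$ are the two on its boundary. An arc is *short* in $C$ if it has an endpoint in $C$. It is *long* in $C$ if it meets $C$ and is not short. If $n(C)$ is the number of short arcs, then disjointness gives

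$$\sum_C n(C)\le 2n.\tag{3}$$

The next lemma explains why the doors were chosen to be vertical.

**Lemma 3.3** *If $a$ is long in $C$, then $a\cap C$ is a single subarc joining the two doors of $C$.*

**Proof:** The arc avoids the walls and has no endpoint in $C$. Hence both ends of every component of $a\cap C$ are points where $a$ crosses a door. Since $a$ is $x$-monotone, it meets each door at most once. □

For a wall $W$, let $\xi(W)$ be the sequence obtained by walking along $W$ and recording, at each foot, the arc that carries the base of that tether. Every arc in $\xi(W)$ is short or long in the corridor. Lemma 3.4 is our trapping lemma.

**Lemma 3.4** *Let $W$ be a wall of $C$, and let $a\neq b$ be long in $C$. If $\xi(W)$ contains an alternation of $a$ and $b$ of length $j$, then $a$ and $b$ cross at least $j-1$ times inside $C$.*

**Proof:** Consider the plane graph formed by $\partial C$, $a\cap C$, and $b\cap C$. It is built from a cycle by adding paths with distinct ends, so it is 2-connected. Thus its face $R\subset C$ adjacent to $W$ is bounded by a simple cycle.

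By Lemma 3.3, each of $a$ and $b$ separates $W$ from the other wall, and from the parts of the doors that lie beyond that arc. Therefore $\partial R$ consists of $W$, a piece of each door, and a simple path $P\subset a\cup b$ from one door to the other.

The $j$ tethers of the alternation start on $W$ and meet no arc before their bases. They are thus disjoint crosscuts of $R$ from $W$ to $P$. It follows that their bases appear on $P$ in the same order as their feet appear on $W$. So $P$ changes between $a$ and $b$ at least $j-1$ times. Each change takes place at a different crossing of $a$ and $b$ in $C$. □

In terms of sequences, Theorem 2.1 permits an alternation of length $c+3$ between two arcs that cross $c$ times. A long arc behaves as though it had an implied occurrence at each door, one before $\xi(W)$ and one after. These take up two places in any alternation and leave only $c+1$. We use the case $c=s$ to limit repetitions on one wall. We use the case $c=0$ to limit the number of walls that two arcs can share.

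# 4 Transcribing Walls

In each corridor $C$, choose a wall on which at least as many long arcs appear as on the other, and call it the *principal* wall. Let $L(C)$ be the set of long arcs that appear on it, and put
$$I=\sum_C|L(C)|.$$

Lemma 4.1 separates the contribution of the endpoints from everything else.

**Lemma 4.1** $\mathrm{size}(\mathcal F)=O\big(\lambda_{s+2}(n)+I\cdot\lambda_s(n)/n\big)$.

**Proof:** Let $W$ be a wall of $C$. Its tethers correspond to cyclically consecutive sides of one marked face. They therefore form at most two contiguous blocks of the label sequence that Theorem 2.1 provides for that face. Let $\sigma$ be one such nonempty block. We derive two sequences from it.

- Let $\sigma'$ consist of the labels in $\sigma$ that belong to short arcs. Collapsing each run to one term gives a sequence of order $s+2$ on at most $4n(C)$ symbols. So $\sigma'$ has at most $\lambda_{s+2}(4n(C))$ runs.
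- Let $\sigma''$ consist of the other terms of $\sigma$, with each label replaced by its arc. By Lemma 3.4, it has no alternation of length $s+2$. It has at most $|L(C)|$ symbols, and hence at most $\lambda_s(|L(C)|)$ runs.

Cut $\sigma$ just before each term that starts a run of $\sigma'$ or of $\sigma''$. This produces at most $\lambda_{s+2}(4n(C))+\lambda_s(|L(C)|)$ nonempty pieces. Each piece involves at most one label of a short arc and at most one long arc, so it has at most five labels. It also has order $s+2$, so its length is at most $\lambda_{s+2}(5)=O(1)$.

Every tether has its foot on a wall. Summing over all blocks and walls,
$$\mathrm{size}(\mathcal F)=O\Big(\sum_C\lambda_{s+2}(4n(C))+\sum_C\lambda_s(|L(C)|)\Big).$$
By (1) and (3), the first sum is at most $\lambda_{s+2}(8n)=O(\lambda_{s+2}(n))$. By (1), the second is at most $2I\lambda_s(n)/n$. □

**Lemma 4.2** *Two distinct arcs belong together to at most $s$ of the sets $L(C)$.*

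**Proof:** If $a,b\in L(C)$, then the principal wall of $C$ contains $ab$ or $ba$. By Lemma 3.4, the arcs cross inside $C$. The corridors are disjoint, and the arcs cross at most $s$ times in all. □

These two lemmas already remove the logarithm when $m\le\sqrt n$. The resulting bound is the analogue of Canham's bound for lines [4], and is worth seeing before the general case.

**Theorem 4.3** *If $s=1$, then $\mathrm{size}(\mathcal F)=O(m^2+n\alpha(n))$.*

**Proof:** An arc that belongs to $k$ of the sets $L(C)$ determines at least $k-1$ pairs of corridors. By Lemma 4.2, no pair is determined by two arcs. Hence $I\le n+\binom{3m}{2}$, and Lemma 4.1 applies. □

To do better, we realize $I$ as a number of incidences in the plane.

**Lemma 4.4** *There are points $p_C$, one for each corridor, and simple curves $a^*$, one for each $a\in\Gamma$, with the following properties.*

*(i) $p_C\in a^*$ if and only if $a\in L(C)$.*

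*(ii) Apart from the points $p_C$, two curves $a^*$ and $b^*$ meet exactly at the crossings of $a$ and $b$.*

**Proof:** The principal walls are disjoint subarcs of $\partial U$. Attach pairwise disjoint thin disks to them on the outside of $U$, and place $p_C$ in the interior of the disk belonging to $C$.

For each $a\in L(C)$, choose one tether from $a$ to the principal wall of $C$, and extend it within the disk to $p_C$. The extensions can be made disjoint except at $p_C$. An extended tether meets $\bigcup\Gamma$ only at its base.

Now replace a tiny piece of $a$ around this base by a detour. The detour runs along one side of the extended tether to $p_C$ and returns along the other side. Doing this for every $C$ with $a\in L(C)$ gives $a^*$. If the detours are thin enough, they meet one another only at the points $p_C$, and they meet no other part of any curve. □

# 5 General Upper Bounds

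We now drop the assumptions of connectivity and $m\ge2$, and prove the main result.

**Theorem 5.1** *In an arrangement of $n$ $x$-monotone pseudo-segments with $t$ crossings, any $m$ faces have total size*
$$O\big(m^{2/3}t^{1/3}+n\,\alpha(2+t/n)\big).$$

**Proof:** First suppose that $\Gamma$ is connected, and that $\mathcal F$ consists of the unbounded face and $m\ge0$ bounded faces. We claim that
$$\mathrm{size}(\mathcal F)=O\big(m^{2/3}t^{1/3}+n\alpha(n)\big).\tag{4}$$
For $m\le1$ this follows from Theorem 2.1.

For $m\ge2$, take the points and curves of Lemma 4.4. Draw a graph on the at most $3m$ points $p_C$, whose edges are the pieces of the curves $a^*$ between consecutive points. It has at least $I-n$ edges and at most $t$ crossings. It is simple, because by Lemma 4.2 two of the points lie together on at most one curve. Theorem 2.2 and (2) give
$$I=O(n+m+m^{2/3}t^{1/3})=O(n+m^{2/3}t^{1/3}).$$
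Since $\lambda_1(n)=n$, Lemma 4.1 yields (4).

Now let $\Gamma$ be arbitrary. We first break it into small components. Put $d=\lceil2+t/n\rceil$. The plane graph $H$ of the arrangement has $2n+t\le dn$ vertices and maximum degree at most 4. By Theorem 2.4 with $r=d^2$, there are $O(n)$ vertices whose removal leaves components with at most $d^2$ vertices.

In every edge incident to one of these vertices, delete one short open interval from the interior. The result is a family $\Gamma'$ of $O(n)$ $x$-monotone pseudo-segments with the same $t$ crossings. Each component of $\Gamma'$ contains at most $d^2$ vertices of $H$. Every arc of $\Gamma'$ contains a vertex of $H$, and each such vertex lies on at most two arcs. So each component has at most $2d^2$ arcs.

Every face of $\mathcal A(\Gamma)$ lies in a face of $\mathcal A(\Gamma')$, and every old edge contains a new edge. Thus the given faces lie in at most $m$ new faces, whose total size is at least as large.

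Apply Lemma 3.1 to these new faces, and apply (4) to each component. If the $i$th component has $n_i$ arcs and $t_i$ crossings, the total size is
$$O\Big(\sum_i m_i^{2/3}t_i^{1/3}+\sum_i n_i\,\alpha(2d^2)\Big).$$
By Hölder's inequality, the first sum is at most $m^{2/3}t^{1/3}$. The second is $O(n\alpha(2+t/n))$. □

Together with the lower bounds of [9, 21, 3] displayed in Section 1, this settles the problem for segments.

**Corollary 5.2** *For $1\le m\le n^2$,*
$$K(m,n)=\Theta\big(m^{2/3}n^{2/3}+n\alpha(n)\big).$$
*For $n\le t\le n^2$ and $1\le m\le t$,*
$$K(m,n,t)=\Theta\big(m^{2/3}t^{1/3}+n\alpha(t/n)\big).$$
*The same bounds hold for $x$-monotone pseudo-segments.*

Sections 3 and 4 were written for arbitrary $s$, so only the incidence bound has to change in the general case.

**Theorem 5.3** *Fix $s\ge1$. In an arrangement of $n$ $x$-monotone arcs, any two of which cross at most $s$ times, any $m$ faces have total size*
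$$O\Big(\tfrac{\lambda_s(n)}{n}\cdot m^{\frac{s+1}{2s+1}}\,n^{\frac{2s}{2s+1}}+\lambda_{s+2}(n)\Big).$$

**Proof:** Write $\mu=\frac{s+1}{2s+1}$ and $\nu=\frac{2s}{2s+1}$. First suppose that $\Gamma$ is connected, and that $\mathcal F$ consists of the unbounded face and $m$ bounded faces. If $m\le1$, Theorem 2.1 gives the bound.

Otherwise take the points and curves of Lemma 4.4. By Lemma 4.2, any $s+1$ of the points lie together on at most one curve, and two curves have at most $2s$ common points. Theorem 2.3 with $k=s+1$ and $c=2s$ gives
$$I=O(m^\mu n^\nu+m+n).$$
By (2) we have $m\le sn^2$, so $m=O(m^\mu n^\nu)$. The bound now follows from Lemma 4.1 and $\lambda_s(n)\le\lambda_{s+2}(n)$.

For arbitrary $\Gamma$, apply Lemma 3.1, and let the $i$th component have $n_i$ arcs. By (1), we have $\sum_i\lambda_{s+2}(n_i)\le\lambda_{s+2}(n)$ and $\lambda_s(n_i)/n_i\le2\lambda_s(n)/n$. Since $\mu+\nu\ge1$, Hölder's inequality gives
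$$\sum_i m_i^\mu n_i^\nu\le n^{\mu+\nu-1}\sum_i m_i^\mu n_i^{1-\mu}\le m^\mu n^\nu.$$
Summing the bounds for the components completes the proof. □

In particular, the single-face bound $O(\lambda_{s+2}(n))$ continues to hold for up to $n^{1/(s+1)}$ faces. The first term of Theorem 5.3 equals $\sqrt m\,\lambda_s(n)\cdot(\sqrt m/n)^{1/(2s+1)}$. The theorem therefore improves on $O(\sqrt m\,\lambda_{s+2}(n))$ by a polynomial factor whenever $n^{\varepsilon}\le m\le n^{2-\varepsilon}$.

# 6 Discussion

The two terms of Corollary 5.2 have separate causes. The term $n\alpha(n)$ is paid by arcs in the corridors where they end, and an arc ends in at most two corridors. In every other corridor the arc is trapped, and its appearances on a wall behave like one incidence with a point. Since the corridors are built from the chosen faces in a single step, there is no recursion in which an endpoint could be charged repeatedly.

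Monotonicity is essential to our argument only in Lemma 3.3. An arc with a bounded number of local extrema in $x$ can be split into monotone pieces by opening small gaps, as in the proof of Theorem 5.1. Our upper bounds therefore cover such arcs, including algebraic arcs of bounded degree. An arbitrary Jordan arc may leave a corridor by the door through which it entered, and we have not proved the bounds in that generality.

For $s\ge2$ we do not claim that Theorem 5.3 is tight. Its first term comes from Theorem 2.3, whose tightness is itself a major open problem. By Lemmas 4.1 and 4.4, a better incidence bound for the curves $a^*$ would carry over to faces.

Finally, the proof gives no algorithm, because the corridors are defined in terms of the faces one would like to compute. It would be interesting to know whether they can be found first, and whether this leads to an optimal algorithm for segments like that of Wang [20] for lines.

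# References

[1] P. K. Agarwal, B. Aronov, and M. Sharir. On the complexity of many faces in arrangements of pseudo-segments and of circles. In *Discrete and Computational Geometry: The Goodman–Pollack Festschrift*. Springer, 2003.

[2] M. Ajtai, V. Chvátal, M. Newborn, and E. Szemerédi. Crossing-free subgraphs. *Ann. Discrete Math.* 12, 1982.

[3] B. Aronov, H. Edelsbrunner, L. Guibas, and M. Sharir. The number of edges of many faces in a line segment arrangement. *Combinatorica* 12, 1992.

[4] R. J. Canham. A theorem on arrangements of lines in the plane. *Israel J. Math.* 7, 1969.

[5] K. Clarkson, H. Edelsbrunner, L. Guibas, M. Sharir, and E. Welzl. Combinatorial complexity bounds for arrangements of curves and spheres. *Discrete Comput. Geom.* 5, 1990.

[6] T. K. Dey and J. Pach. Extremal problems for geometric hypergraphs. *Discrete Comput. Geom.* 19, 1998.

[7] F. T. Leighton. *Complexity Issues in VLSI*. MIT Press, 1983.

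[8] H. Edelsbrunner, L. Guibas, and M. Sharir. The complexity and construction of many faces in arrangements of lines and of segments. *Discrete Comput. Geom.* 5, 1990.

[9] H. Edelsbrunner and E. Welzl. On the maximal number of edges of many faces in an arrangement. *J. Combin. Theory Ser. A* 41, 1986.

[10] S. Har-Peled. Multicolor combination lemma. *Comput. Geom.* 12, 1999.

[11] L. Guibas, M. Sharir, and S. Sifrony. On the general motion-planning problem with two degrees of freedom. *Discrete Comput. Geom.* 4, 1989.

[12] S. Hart and M. Sharir. Nonlinearity of Davenport-Schinzel sequences and of generalized path compression schemes. *Combinatorica* 6, 1986.

[13] S. Kapoor, S. N. Maheshwari, and J. S. B. Mitchell. An efficient algorithm for Euclidean shortest paths among polygonal obstacles in the plane. *Discrete Comput. Geom.* 18, 1997.

[14] R. J. Lipton and R. E. Tarjan. Applications of a planar separator theorem. *SIAM J. Comput.* 9, 1980.

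[15] J. Pach and M. Sharir. On the number of incidences between points and curves. *Combin. Probab. Comput.* 7, 1998.

[16] S. Pettie. Sources of superlinearity in Davenport-Schinzel sequences. arXiv preprint, 2007.

[17] R. Pollack, M. Sharir, and S. Sifrony. Separating two simple polygons by a sequence of translations. *Discrete Comput. Geom.* 3, 1988.

[18] M. Sharir and P. K. Agarwal. *Davenport-Schinzel Sequences and Their Geometric Applications*. Cambridge University Press, 1995.

[19] L. A. Székely. Crossing numbers and hard Erdős problems in discrete geometry. *Combin. Probab. Comput.* 6, 1997.

[20] H. Wang. An optimal algorithm for computing many faces in line arrangements. arXiv:2603.04863, 2026.

[21] A. Wiernik and M. Sharir. Planar realizations of nonlinear Davenport-Schinzel sequences by segments. *Discrete Comput. Geom.* 3, 1988.
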